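\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,a4,hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sh}{\mathbin{\#}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Free spheres and free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The von Neumann algebra of the free sphere $S^{N-1}_+$ is shown to be isomorphic to the free group factor $L(\F_\infty)$ for every $N\ge3$. The isomorphism takes the antipodal map to the sign change of a free semicircular family, so the free projective spaces also give $L(\F_\infty)$.

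The proof rests on a criterion for recognising free group factors from a Markov dynamics, which combines a coupling of two random walks with an absorption argument. On the free sphere this dynamics is an invariant diffusion. We compute its generator, and deduce that the tangent bimodule of the Laplace operator of Das, Franz and Wang consists of $N-2$ copies of the coarse bimodule.
\end{abstract}

\maketitle

\section*{Introduction}

One of the first things to ask about a noncommutative space is what it is as a measure space, that is, which von Neumann algebra it generates. Among the three spheres of Banica and Goswami \cite{BG}, the classical one gives an abelian algebra, and the half-liberated one has a faithful model by $2\times2$ matrices. The third is the free sphere $S^{N-1}_+$, whose self-adjoint coordinates satisfy the single relation
\[
x_1^2+\cdots+x_N^2=1 .
\]
Its von Neumann algebra $L^\infty(S^{N-1}_+)$ is generated by one row of the fundamental matrix of the free orthogonal quantum group $O_N^+$.

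Das, Franz and Wang \cite{DFW} described the invariant Markov semigroups on these spheres and singled out a Laplace operator on each. For the free sphere with $N\ge3$ they found an infinite spectral dimension, and they suggested looking for further invariants. The whole fundamental matrix of $O_N^+$ generates a factor that is not a free group factor, by Brannan and Vergnioux \cite{BV}. To our knowledge, the algebra generated by one row has not been identified for any $N\ge3$.

In this paper we prove that
\[
L^\infty(S^{N-1}_+)\cong L(\F_\infty)\qquad\text{for every }N\ge3,
\]
see Theorem \ref{thm-main}. The range of $N$ is optimal, because for $N=2$ the free and half-liberated spheres coincide. The isomorphism is equivariant for the antipodal map, and so the same statement holds for the free projective space, whose coordinates are the products $x_ix_j$. In particular, no invariant of the von Neumann algebra distinguishes the free spheres with $N\ge3$ from one another.

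The integer $N$ can be recovered from the Laplace operator. Let $\Delta_+$ be that operator, taken positive and with eigenvalue $1$ on the coordinates. Theorem \ref{thm-laplace} gives an explicit derivation $\delta_h$ such that
\[
\|\delta_ha\|_2^2=(N-2)\langle a,\Delta_+a\rangle ,
\]
and shows that its range generates exactly $N-2$ copies of the coarse bimodule.

Several methods for recognising free group factors are known. Free monotone transport \cite{GS} treats small perturbations of a semicircular family, whose variables satisfy no relation. OpenAI \cite{OAI} recently proved that all free group factors are isomorphic, by moving a family of free Haar unitaries very little while a long word in them captures an additional generator. Shlyakhtenko obtained a C$^*$-algebraic version for semicircular systems \cite{Sh26b}, and proved that surface groups give free group factors \cite{Sh26a}. These arguments start from free generators. The free sphere comes with neither free generators nor a group basis.

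Our approach uses a random walk on $M=L^\infty(S^{N-1}_+)$ whose steps are automorphisms of $M*L(\F_\infty)$, and has two independent halves:
\[
M\;\cong\;M*L(\F_\infty)\;\cong\;L(\F_\infty).
\]
For the first isomorphism, we show that a suitable polynomial of high frequency, evaluated after a very short walk, is close to a free generator. For the second, we couple the walk with another one that stays inside an ultrapower of $L(\F_\infty)$. The two walks approach each other because of a curvature inequality, which holds down to $N=3$.

Some ideas are borrowed. Capturing a generator by a small perturbation and then passing to a limit is the strategy of \cite{OAI}. The equation of our flow is an instance of the extension of derivations proposed by Shlyakhtenko in \cite{Sh09}, where analyticity is also used to prove stationarity; general free diffusions are constructed in \cite{Dab14}. The second half is modelled on the parallel coupling of Brownian motions \cite{Ken} and on Vershik's standardness criterion \cite{ES}. No result of \cite{OAI,Sh26a,Sh26b} is used in the proofs. By \cite{OAI}, one may replace $L(\F_\infty)$ by $L(\F_2)$ in our statements.

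The paper is arranged as follows.

Section \ref{sec-prelim} contains facts about semicircular families, a Baire category lemma, and the results on the free sphere that we quote.

In Section \ref{sec-flows} we define flows and their random walks. Sections \ref{sec-absorb} and \ref{sec-couple} prove the two isomorphisms above under general hypotheses on a flow, and Section \ref{sec-summary} states the resulting criterion.

Section \ref{sec-spheres} is devoted to the free spheres. We construct the flow, compute its generator, and verify the hypotheses of the criterion.

We work only with von Neumann algebras. It would be interesting to know whether the reduced C$^*$-algebra of $S^{N-1}_+$ is generated by a free semicircular family.

\subsection*{Conventions:}
Every von Neumann algebra carries a faithful normal tracial state, denoted $\tau$, and all embeddings and automorphisms preserve it. On matrices we use the unnormalised trace $\Tr=\Tr_n\otimes\tau$ and the corresponding $2$-norm. For a tuple, $\|y\|_2^2=\sum_i\|y_i\|_2^2$. Distances are taken in the $2$-norm. Conditional expectations are written $E_F$, and $\E$ is the expectation of a classical random variable.

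\section{Preliminaries}\label{sec-prelim}

\subsection{Semicircular families over a graded algebra}

A \emph{grading} is an automorphism $\pi$ with $\pi^2=\mathrm{id}$. An element is even or odd if $\pi$ multiplies it by $1$ or $-1$, and a map is \emph{graded} if it intertwines the gradings. Free products, tensor products and ultrapowers carry the induced gradings. Semicircular generators always have variance one, are odd, and are free from one another. We put $\cL=W^*(s_1,s_2,\dots)\cong L(\F_\infty)$.

Let $F^e=F\bar\otimes F^{\mathrm{op}}$, so that $(a\otimes b)(c\otimes d)=ac\otimes db$. A matrix over $F^e$ is \emph{real} if its entries are fixed by the conjugate-linear $*$-automorphism $J(a\otimes b)=b^*\otimes a^*$.

Let $s=(s_1,\dots,s_n)$ be a semicircular family free from $F$. Put $(a\otimes b)\sh s_j=as_jb$, and $K\sh s=\sum_jK_j\sh s_j$ for a row $K$. Matrices act row by row. The map $K\mapsto K\sh s$ extends to an isometry from the rows over $L^2(F^e)$ onto a sub-bimodule of $L^2(F*W^*(s))$, the \emph{first chaos}. We have $(K\sh s)^*=J(K)\sh s$, and the bimodule structure corresponds to left multiplication by $F^e$. More generally, $L^2(F*W^*(s))\ominus L^2(F)$ is a multiple of the coarse bimodule $L^2(F^e)$.

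\begin{lemma}\label{lem-rot}
Let $O\in M_n(F^e)$ be a real unitary. There is an automorphism of $F*W^*(s)$ that fixes $F$ and sends $s$ to $O\sh s$. It is graded if $O$ is even.
\end{lemma}

\begin{proof}
This is second quantisation for $F$-valued semicircular systems \cite{Sh99}. The space $L^2(F*W^*(s))$ is the full Fock space over the bimodule of rows. For a bounded row $K$, the element $K\sh s$ acts as $\ell(K)+\ell(JK)^*$, where $\ell$ denotes creation. The unitary $K\mapsto KO$ commutes with the bimodule structure and with $J$. Its tensor powers therefore define a unitary that fixes the vacuum, commutes with $F$, and conjugates $K\sh s$ to $KO\sh s$. The matrix $O^*$ gives the inverse. If $O$ is even, then $O\sh s$ is odd.
\end{proof}

\subsection{Passing to the limit}

\begin{lemma}\label{lem-baire}
Let $M$ be a graded algebra generated by a finite self-adjoint tuple $x$, and let $\cN=M*\cL$.
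\begin{enumerate}
\item[(a)] Suppose that for every $\eta>0$ some graded automorphism $\gamma$ of $\cN$ satisfies $\|\gamma(x)-x\|_2<\eta$ and $\dist(s_1,\gamma(M))<\eta$. Then $M\cong\cN$ as graded algebras.
\item[(b)] Suppose that for every $\eta>0$ some graded automorphism $\gamma$ of $\cN$ satisfies $\dist(\gamma(x),\cL)<\eta$. Then $\cL\cong\cN$ as graded algebras.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Q=M$ in case (a) and $Q=\cL$ in case (b). We claim that for all $k$ and $\eta$ there is a graded automorphism $\gamma$ such that $x$ and $s_1,\dots,s_k$ lie within $\eta$ of $\gamma(Q)$, and which moves $x$ in case (a), and $s_1,\dots,s_k$ in case (b), by less than $\eta$.

In case (b), apply the hypothesis to $M*W^*(s_{k+1},s_{k+2},\dots)$. Extend the automorphism by the identity on $s_1,\dots,s_k$, and take its inverse.

In case (a), apply the hypothesis successively to $M*W^*(s_l,s_{k+1},s_{k+2},\dots)$ for $l=1,\dots,k$. This gives automorphisms $\gamma_l$, which we extend by the identity on the other generators, and polynomials $y_l$ in $x$ with $\gamma_l(y_l)$ close to $s_l$. We may arrange that $\gamma_l$ moves $x,y_1,\dots,y_{l-1}$ as little as we like. Since $\gamma_1\cdots\gamma_{l-1}$ fixes $s_l$, the product $\gamma_1\cdots\gamma_k$ sends $y_l$ close to $s_l$. This proves the claim.

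Conditional expectations do not increase the operator norm. The claim therefore implies that, for each $b\in\cN$, there are graded automorphisms $\gamma_n$ with $\gamma_n|_Q\to\mathrm{id}$ pointwise in $2$-norm and $\dist(b,\gamma_n(Q))\to0$.

Let $\mathcal X$ be the closure of the set of restrictions $\gamma|_Q$ of graded automorphisms, in the Polish space of embeddings $Q\to\cN$. For $b\in\cN$ and $\eta>0$, the set of $\varphi\in\mathcal X$ with $\dist(b,\varphi(Q))<\eta$ is open. It is also dense: given $\gamma$, choose $\gamma_n$ for the element $\gamma^{-1}(b)$ and consider $\gamma\gamma_n$. By Baire's theorem, some $\varphi\in\mathcal X$ has dense range. This $\varphi$ is onto and graded.
\end{proof}

\subsection{The free sphere}\label{subsec-facts}

Let $N\ge3$, let $u=(u_{ij})$ be the fundamental matrix of $O_N^+$, and let $\tau$ be the Haar trace. Put $x_i=u_{1i}$. Then $L^\infty(S^{N-1}_+)=W^*(x_1,\dots,x_N)$, graded by the antipodal map $x\mapsto-x$. The $*$-algebra $\cO$ generated by $x$ carries the coaction $x_i\mapsto\sum_jx_j\otimes u_{ji}$.

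Let $H_k\subset(\C^N)^{\otimes k}$ consist of the tensors killed by every contraction of two adjacent legs. These spaces carry the pairwise inequivalent irreducible representations $u^{(k)}$ of $O_N^+$ \cite{Ban}. Their dimensions satisfy $U_{-1}=0$, $U_0=1$ and $U_{k+1}=NU_k-U_{k-1}$. We use the following results.

\begin{enumerate}
\item[(S1)] \cite{BG}, \cite[Section 7]{DFW}. The algebra $\cO$ is universal for the relation $\sum x_i^2=1$. Evaluation at $x$ maps $H_k$ bijectively onto a $*$-invariant subspace $D_k$. These subspaces are orthogonal, and $D_0\oplus\dots\oplus D_d$ is the space of polynomials of degree at most $d$. In a suitable orthonormal basis, $D_k$ is spanned by the first row of $u^{(k)}$, and $u^{(k)}_{11}=q_k(x_1)$. Here the polynomials $q_k$ satisfy $q_k(1)=1$ and
\begin{equation}\label{eq-rec}
U_k\,t\,q_k(t)=a_kq_{k+1}(t)+a_{k-1}q_{k-1}(t),
\end{equation}
where $a_{-1}=0$ and $a_k+a_{k-1}=U_k$.
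\item[(S2)] \cite{BCZ}. The law $\mu$ of $x_1$ is symmetric and supported in $[-\rho,\rho]$, where $\rho=2/\sqrt{N+2}<1$.
\item[(S3)] \cite{Ver}. There are constants $c,r$ such that $\|a\|\le c(1+d)^r\|a\|_2$ for every polynomial $a$ of degree at most $d$ in the $u_{ij}$.
\item[(S4)] \cite{BCV}, and \cite{Chi} for $N=3$. The algebra $L^\infty(O_N^+)$ embeds in an ultrapower $R^\omega$ of the hyperfinite II$_1$ factor.
\end{enumerate}

We write $\Pi_k$ for the orthogonal projection onto $D_k$. The $q_k$ form an orthogonal basis of $L^2(\mu)$, with $\|q_k\|_2^2=1/U_k$. The Laplace operator of \cite{DFW} is $-(N-1)\Delta_+$, where $\Delta_+$ acts on $D_k$ as the scalar $q_k'(1)$.

The recursion for $U_k$ gives $U_{k+1}\ge2U_k$ and $U_k-U_{k-1}\ge2^k$, with strict inequality in the latter for $k\ge2$. By induction, $U_k-U_{k-1}\le a_k\le U_k$. Hence the numbers $G_k=\sum_{j\ge k}1/a_j$ satisfy
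\begin{equation}\label{eq-G}
G_0<2\le N-1 .
\end{equation}
Differentiating \eqref{eq-rec} at $t=1$ and summing over $k$ gives
\begin{equation}\label{eq-incr}
0<q_{k+1}'(1)-q_k'(1)=\frac{U_0+\dots+U_k}{a_k}\le4 .
\end{equation}

\section{Flows and their random walks}\label{sec-flows}

In Sections \ref{sec-flows}--\ref{sec-summary}, $M$ is any graded algebra generated by odd self-adjoint elements $x_1,\dots,x_N$, and $\cO$ is the unital $*$-algebra they generate.

\begin{definition}\label{def-flow}
A \emph{flow} over $M$ is a family $(\alpha_t)_{0<t<t_0}$ of graded automorphisms of $M*W^*(s)$, where $s=(s_1,\dots,s_N)$, with the following property. There are linear maps $\delta:\cO\to M_{1\times N}(M^e)$ and $\Delta:\cO\to L^2(M)$ such that, for each $a\in\cO$ and in $2$-norm,
\[
\alpha_t(a)=a+t\,\delta a\sh s+O(t^2),\qquad E_M\alpha_t(a)=a-\frac{t^2}2\Delta a+O(t^3).
\]
\end{definition}

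If $a$ is odd and self-adjoint, then so is $\delta a\sh s$. Hence the row $\delta a$ is even and real.

Take free semicircular $N$-tuples $s^{(1)},s^{(2)},\dots$, and put $F_j=M*W^*(s^{(1)},\dots,s^{(j)})$. Given step sizes $\eps_j\in(0,t_0)$, let $\alpha^{(j)}$ act as $\alpha_{\eps_j}$ on $M*W^*(s^{(j)})$ and fix all other semicircular generators. The \emph{random walk} is the sequence of automorphisms
\[
\theta_n=\alpha^{(1)}\alpha^{(2)}\cdots\alpha^{(n)},\qquad\theta_0=\mathrm{id}.
\]
The automorphism $\theta_n$ preserves $F_n$ and fixes $s^{(j)}$ for $j>n$. We write $\theta_n$ also for its action on $F_n^e$. The \emph{duration} of a set of steps is the sum of the numbers $\eps_j^2$.

\begin{lemma}\label{lem-short}
For each finite-dimensional subspace $V\subset\cO$ there is a constant $c_V$ with the following property. If the steps $n+1,\dots,n'$ have duration $u\le1$, then
\[
\|\theta_{n'}(a)-\theta_n(a)\|_2\le c_V\sqrt u\,\|a\|_2\qquad(a\in V).
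\]
\end{lemma}

\begin{proof}
Write
\[
\theta_j(a)-\theta_{j-1}(a)=\theta_{j-1}\big(\alpha^{(j)}a-E_M\alpha^{(j)}a\big)+\theta_{j-1}\big(E_M\alpha^{(j)}a-a\big).
\]
The first terms have norm $O(\eps_j)$ and lie in the mutually orthogonal spaces $L^2(F_j)\ominus L^2(F_{j-1})$. The second terms have norm $O(\eps_j^2)$.
\end{proof}

\section{Absorption of free generators}\label{sec-absorb}

\begin{definition}\label{def-flat}
A flow \emph{has flat high frequencies} if there are numbers $\Lambda_m\to\infty$ and random odd self-adjoint elements $y_m$, each with values in a finite-dimensional subspace of $\cO$, such that the following hold for $\Gamma_m=\Lambda_m^{-1}\,\delta y_m(\delta y_m)^*\in M^e$:
\begin{enumerate}
\item[(H1)] $\E\|y_m\|_2^2\le1$ and $\E\|\Delta y_m-\Lambda_my_m\|_2^2=o(\Lambda_m^2)$;
\item[(H2)] $\|\E\Gamma_m-1\|_2\to0$;
\item[(H3)] $\sup_m\E\|\Gamma_m\|_2^2<\infty$.
\end{enumerate}
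\end{definition}

Throughout this section we fix such a flow. After a short walk, $y_m$ is close to a sum of terms $K_j\sh s^{(j)}$ whose total covariance has mean nearly $1$.

\begin{lemma}\label{lem-block}
There is a constant $c$ with the following property. For all $h,u\in(0,1)$ there are a random element $y=y_m$, a walk of $n$ steps and duration $u$, and constants $c_j>0$, such that the rows $K_j=c_j\theta_{j-1}(\delta y)$ satisfy
\begin{gather*}
\E\Big\|\theta_n(y)-\sum_{j=1}^nK_j\sh s^{(j)}\Big\|_2^2\le h^2,\\
\Big\|\E\sum_jK_jK_j^*-1\Big\|_2\le h,\qquad
\E\Big(\sum_j\|K_jK_j^*\|_2\Big)^2\le c .
\end{gather*}
\end{lemma}

\begin{proof}
Fix $m$ and write $y=y_m$, $\Lambda=\Lambda_m$. Take $n$ steps of size $\eps=\sqrt{u/n}$, and put $w_j=e^{-\Lambda(n-j)\eps^2/2}$ and $c_j=\eps w_j$. Telescoping gives
\[
\theta_n(y)-w_0y=\sum_{j=1}^nw_j\,\theta_{j-1}\big(\alpha^{(j)}y-e^{-\Lambda\eps^2/2}y\big).
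\]
By Definition \ref{def-flow},
\[
\alpha^{(j)}y-e^{-\Lambda\eps^2/2}y=\eps\,\delta y\sh s^{(j)}+\frac{\eps^2}2(\Lambda-\Delta)y+r_j+O(\eps^3),
\]
where $r_j=O(\eps^2)$ lies in $L^2(F_j)\ominus L^2(F_{j-1})$. The implied constants are at most $\|y\|_2$ times a number depending only on $m$.

The vectors $\theta_{j-1}(r_j)$ are orthogonal, so the last two terms contribute $O(\eps)$ in total. As $n\to\infty$,
\[
\frac{\eps^2}2\sum_jw_j\to\frac{1-e^{-\Lambda u/2}}\Lambda,\qquad\Lambda\sum_jc_j^2\to1-e^{-\Lambda u}.
\]
Consequently
\[
\Big\|\theta_n(y)-\sum_jK_j\sh s^{(j)}\Big\|_2\le\big(e^{-\Lambda u/2}+o(1)\big)\|y\|_2+\frac{1+o(1)}\Lambda\|\Delta y-\Lambda y\|_2 .
\]
Moreover $K_jK_j^*=\Lambda c_j^2\,\theta_{j-1}(\Gamma_m)$. The three estimates follow from (H1), (H2) and (H3), on taking first $m$ and then $n$ large.
\end{proof}

The covariance $\sum_jK_jK_j^*$ itself need not be close to $1$. We overcome this by using many independent polynomials at widely separated frequencies.

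\begin{theorem}\label{thm-absorb}
If $M$ admits a flow with flat high frequencies, then $M\cong M*\cL$ as graded algebras.
\end{theorem}

\begin{proof}
Name the generators of $\cL$ as a single variable $s_0$ and the tuples $s^{(1)},s^{(2)},\dots$. We verify the hypothesis of Lemma \ref{lem-baire}(a) for $s_0$. Fix $h\in(0,1)$, put $\ell_b=(1-h/2)^b$, and choose $B$ with $\ell_B^2\le h$. All implied constants below are independent of $h$ and $B$.

\smallskip
\emph{Step 1: the walk.} Concatenate $B$ walks given by Lemma \ref{lem-block}, with independent random elements $y^1,\dots,y^B$. Let $I_b=\{n_{b-1}+1,\dots,n_b\}$ be the steps of the $b$-th walk, and put $\theta=\theta_{n_B}$. By Lemma \ref{lem-short}, the durations can be chosen successively so small that
\begin{equation}\label{eq-still}
\|\theta(x)-x\|_2\le h,\qquad\E\|\theta(y^b)-\theta_{n_b}(y^b)\|_2^2\le h^2 .
\end{equation}
The automorphisms $\theta_j$ are not random. For $j\in I_b$, put $A_j=\sqrt h\,c_j\theta_{j-1}(\delta y^b)$. This is an even real row over $F_{j-1}^e$, and it depends only on $y^b$. Set
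\[
Q_b=\sum_{j\in I_b}A_jA_j^*,\qquad S_b=\sum_{j\in I_b}\|A_jA_j^*\|_2 .
\]
The estimates of Lemma \ref{lem-block} are preserved by $\theta_{n_{b-1}}$, so
\begin{equation}\label{eq-QS}
\|\E Q_b-h\|_2\le h^2,\qquad\E S_b^2\le ch^2 .
\end{equation}
Define
\[
y=\sqrt h\sum_{b=1}^B\ell_{b-1}y^b\in M,\qquad Z=\sum_{b=1}^B\ell_{b-1}\sum_{j\in I_b}A_j\sh s^{(j)} .
\]
Since $\sum_b\ell_{b-1}\le2/h$, Lemma \ref{lem-block} and \eqref{eq-still} give
\begin{equation}\label{eq-yZ}
\big(\E\|\theta(y)-Z\|_2^2\big)^{1/2}\le4\sqrt h .
\end{equation}

\smallskip
\emph{Step 2: rotating $s_0$ towards $Z$.} The unitary part of the invertible matrix
\[
\begin{pmatrix}1&A_j\\-A_j^*&1_N\end{pmatrix}
\]
is even and real. Its first row is $(\beta_j,\beta_jA_j)$, where $\beta_j=(1+A_jA_j^*)^{-1/2}$. By Lemma \ref{lem-rot} there is a graded automorphism $\sigma_j$ that fixes $F_{j-1}$ and all $s^{(i)}$ with $i>j$, and satisfies
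\[
\sigma_j(s_0)=\beta_j\sh s_0+\beta_jA_j\sh s^{(j)} .
\]
Put $\sigma=\sigma_{n_B}\cdots\sigma_1$ and $W_j=\beta_1\cdots\beta_j$, with $W_0=1$. Then $\sigma$ fixes $M$, and induction on the number of factors gives
\[
\sigma(s_0)=W_{n_B}\sh s_0+\sum_jW_jA_j\sh s^{(j)} .
\]
The summands lie in mutually orthogonal first chaoses, so
\begin{equation}\label{eq-inner}
\langle Z,\sigma(s_0)\rangle=\sum_b\ell_{b-1}\sum_{j\in I_b}\tau(W_jA_jA_j^*).
\end{equation}

\smallskip
\emph{Step 3: averaging.} For $j\in I_b$ write $W_j=W_{n_{b-1}}W_j'$. The contraction $W_j'$ depends only on $y^b$. For $r\ge0$ we have
\[
0\le1-(1+r)^{-1/2}\le r/2,\qquad|(1+r)^{-1/2}-1+r/2|\le3r^2/8 .
\]
Telescoping the product $W_j'$ and using the Cauchy--Schwarz inequality, we obtain
\[
\|W_j'-1\|_2\le S_b/2,\qquad\|W_{n_b}'-1+Q_b/2\|_1\le S_b^2 .
\]
By \eqref{eq-QS}, $\|\E W'_{n_b}-(1-h/2)\|_1=O(h^2)$. By independence, $\E W_{n_b}$ is the product of the contractions $\E W'_{n_1},\dots,\E W'_{n_b}$. Hence $\|\E W_{n_b}-\ell_b\|_1=O(bh^2)$. Using independence and \eqref{eq-QS} once more,
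\[
\E\sum_{j\in I_b}\tau(W_jA_jA_j^*)=\tau\big(\E W_{n_{b-1}}\,\E Q_b\big)+O(h^2)=h\ell_{b-1}+O(h^2+bh^3).
\]
Now $\sum_bb\,\ell_{b-1}\le4/h^2$, and $h\sum_{b\le B}\ell_{b-1}^2=1+O(h)$. So \eqref{eq-inner} gives $\E\langle Z,\sigma(s_0)\rangle=1+O(h)$. We also have
\[
\E\|Z\|_2^2=\sum_b\ell_{b-1}^2\,\tau(\E Q_b)=1+O(h),\qquad\|\sigma(s_0)\|_2=1 .
\]
Therefore $\E\|Z-\sigma(s_0)\|_2^2=O(h)$.

Together with \eqref{eq-yZ}, this shows that some realisation satisfies $\|\theta(y)-\sigma(s_0)\|_2=O(\sqrt h)$. For that realisation, $\gamma=\sigma^{-1}\theta$ satisfies $\|\gamma(x)-x\|_2\le h$ and $\|\gamma(y)-s_0\|_2=O(\sqrt h)$. Lemma \ref{lem-baire}(a) applies.
\end{proof}

\section{Couplings}\label{sec-couple}

A \emph{copy} of $x$ in a graded algebra $F$ is the image $z$ of $x$ under a graded embedding $M\to F$. We write $\delta(z)\in M_N(F^e)$ for the image of the matrix with rows $\delta x_1,\dots,\delta x_N$.

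\begin{definition}\label{def-contr}
A flow is \emph{contracting} if there are constants $0\le\kappa<\lambda$ such that $\Delta x_i=\lambda x_i$ for all $i$, and the following holds. For any two copies $z,z'$ of $x$ in a graded algebra $F$, there is an even real self-adjoint unitary $O\in M_N(F^e)$ with
\[
\|\delta(z)O-\delta(z')\|_2^2\le\kappa\,\|z-z'\|_2^2 .
\]
\end{definition}

\begin{theorem}\label{thm-couple}
If $M$ embeds in $R^\omega$ and admits a contracting flow, then $M*\cL\cong\cL$ as graded algebras.
\end{theorem}

\begin{proof}
\emph{Step 1: one step of the coupling.} Let $z,z'$ and $O$ be as in Definition \ref{def-contr}, and let $s$ be free from $F$. By Lemma \ref{lem-rot}, there are graded embeddings of $M*W^*(s)$ into $F*W^*(s)$ sending $(x,s)$ to $(z,O\sh s)$ and to $(z',s)$. Let $z_+$ and $z'_+$ be the images of $\alpha_\eps(x)$. They are again copies of $x$.

Both embeddings intertwine $E_M$ and $E_F$. So, with $d=z-z'$ and $d_+=z_+-z_+'$,
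\begin{align*}
E_Fd_+&=(1-\lambda\eps^2/2)\,d+O(\eps^3),\\
d_+-E_Fd_+&=\eps\,\big(\delta(z)O-\delta(z')\big)\sh s+O(\eps^2).
\end{align*}
These two vectors are orthogonal, and $\|d\|_2\le2\|x\|_2$. Hence
\begin{equation}\label{eq-step}
\|d_+\|_2^2\le\big(1-(\lambda-\kappa)\eps^2\big)\|d\|_2^2+c\,\eps^3,
\end{equation}
where $c$ depends only on the flow.

\smallskip
\emph{Step 2: a starting point.} Write $\cL=\cL_0*W^*(s^{(1)},s^{(2)},\dots)$, where $\cL_0$ is generated by infinitely many semicircular variables. Let $p$ be the spectral projection of one of them for $(0,\infty)$, so that $\pi(p)=1-p$. The II$_1$ factor $p\cL_0p$ contains $R$. Hence $(p\cL_0p)^\omega$ contains a tuple $v$ which has the law of $x$ for the normalised trace. As $x$ and $-x$ have the same law, $z_0'=v-\pi(v)$ is a copy of $x$ in $\cL_0^\omega$.

\smallskip
\emph{Step 3: iteration.} Put $\cL_j=\cL_0*W^*(s^{(1)},\dots,s^{(j)})$ and $\cN_j=M*\cL_j$. Fix a small $\eps$ and start from $z_0=x$ and $z_0'$. Define $z_j,z_j'\in\cN_j^\omega$ by Step 1, with $F=W^*(z_{j-1},z'_{j-1})$ and $s=s^{(j)}$. By construction, $z_j'\in\cL_j^\omega$.

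We claim that $z_j$ is represented by a sequence $(\gamma_{j,n}(x))_n$, where each $\gamma_{j,n}$ is a graded automorphism of $\cN_j$. Suppose this holds for $j-1$, and extend $\gamma_{j-1,n}$ by the identity on $s^{(j)}$. The unitary $O$ belongs to $M_N(F^e)\subset M_N(\cN_{j-1}^e)^\omega$. Take a bounded sequence representing it, average over the involution, $J$ and the grading, and apply the sign function, with $\sgn0=1$. This represents $O$ by even real self-adjoint unitaries $O_n\in M_N(\cN_{j-1}^e)$.

Let $\sigma_n$ be the automorphism of $\cN_j$ that fixes $\cN_{j-1}$ and sends $s^{(j)}$ to $O_n\sh s^{(j)}$. Approximating $O$ in $2$-norm by algebraic tensors shows that $(O_n\sh s^{(j)})_n$ represents $O\sh s^{(j)}$. Thus the sequence $(\sigma_n\gamma_{j-1,n})_n$ induces the embedding $(x,s^{(j)})\mapsto(z_{j-1},O\sh s^{(j)})$. The automorphisms $\gamma_{j,n}=\sigma_n\gamma_{j-1,n}\alpha^{(j)}$ prove the claim for $j$.

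By \eqref{eq-step}, $\limsup_j\|z_j-z_j'\|_2^2\le c\eps/(\lambda-\kappa)$. So for suitable $j$ and $n$ we have $\dist(\gamma_{j,n}(x),\cL)^2\le2c\eps/(\lambda-\kappa)$. Extend $\gamma_{j,n}$ to $M*\cL$ by the identity on the remaining generators. Since $\eps$ is arbitrarily small, Lemma \ref{lem-baire}(b) applies.
\end{proof}

\section{Summary of the criterion}\label{sec-summary}

Theorems \ref{thm-absorb} and \ref{thm-couple} combine as follows.

\begin{theorem}\label{thm-criterion}
Let $M$ be a graded tracial von Neumann algebra generated by finitely many odd self-adjoint elements. Suppose that
\begin{enumerate}
\item $M$ embeds in $R^\omega$;
\item $M$ admits a contracting flow;
\item $M$ admits a flow with flat high frequencies.
\end{enumerate}
Then $M\cong\cL$ as graded algebras. In particular, $M\cong L(\F_\infty)$.
\end{theorem}

\section{The free spheres}\label{sec-spheres}

From now on $N\ge3$ and $M=L^\infty(S^{N-1}_+)$, with the notation of Subsection \ref{subsec-facts}.

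\subsection{The tangent projection}

Define $\Theta\in M^e$ and two columns $T,C$ over $M^e$ by
\[
\Theta=\sum_ix_i\otimes x_i,\qquad T_i=x_i\otimes1+1\otimes x_i,\qquad C_i=x_i\otimes1-1\otimes x_i .
\]
The sphere relation gives
\[
T^*T=2+2\Theta,\qquad C^*C=2-2\Theta,\qquad T^*C=0 .
\]

\begin{lemma}\label{lem-green}
The element $\Theta$ has law $\mu$, so $\|\Theta\|\le\rho<1$. If $(e_\nu)$ is an orthonormal basis of $D_k$, then
\begin{equation}\label{eq-addition}
q_k(\Theta)=U_k^{-1}\sum_\nu e_\nu\otimes e_\nu^* .
\end{equation}
We have $\int q_k(t)(1-t)^{-1}\,d\mu(t)=G_k$. For $a$ in any tracial algebra containing $M$, and $\epsilon=\pm1$,
\begin{equation}\label{eq-green}
\big\|(a\otimes1+\epsilon\,1\otimes a)(2+2\epsilon\Theta)^{-1/2}\big\|_2^2=G_0\|a\|_2^2+\epsilon\sum_k(-\epsilon)^kG_k\|\Pi_ka\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
The antipode $S$ of $O_N^+$ is a trace-preserving $*$-anti-automorphism. So $\mathrm{id}\otimes S$ embeds $M^e$ in $L^\infty(O_N^+)\bar\otimes L^\infty(O_N^+)$. It sends $\Theta$ to $\sum_iu_{1i}\otimes u_{i1}$, the coproduct of $u_{11}$. Hence $\Theta$ has law $\mu$, and $q_k(\Theta)$ is sent to $\sum_\nu u^{(k)}_{1\nu}\otimes u^{(k)}_{\nu1}$. This is \eqref{eq-addition}, because the elements $U_k^{1/2}u^{(k)}_{1\nu}$ are orthonormal.

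Let $g_k$ denote the integral in the statement. By \eqref{eq-rec},
\[
a_k(g_k-g_{k+1})-a_{k-1}(g_{k-1}-g_k)=U_k\int q_k\,d\mu=\delta_{k0}.
\]
So $g_k-g_{k+1}=1/a_k$. Since $\|q_k\|_2\to0$, we have $g_k\to0$, and thus $g_k=G_k$. By the symmetry of $\mu$,
\[
(2+2\epsilon\Theta)^{-1}=\frac12\sum_k(-\epsilon)^kG_kU_k\,q_k(\Theta)\qquad\text{in }L^2 .
\]
Insert \eqref{eq-addition} and pair with $a^*a\otimes1+1\otimes aa^*+\epsilon(a^*\otimes a+a\otimes a^*)$. This gives \eqref{eq-green}.
\end{proof}

The columns $v=T(T^*T)^{-1/2}$ and $\tilde v=C(C^*C)^{-1/2}$ are therefore isometries with orthogonal ranges. Put
\[
P=1-vv^*,\qquad P_h=P-\tilde v\tilde v^* .
\]
These are even real projections in $M_N(M^e)$, with $\Tr P=N-1$ and $\Tr P_h=N-2$. Since $T^*P=0$, there is a unique derivation $\delta:\cO\to M_{1\times N}(M^e)$ such that $\delta x_i$ is the $i$-th row of $P$. The Leibniz rule reads
\[
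\delta(ab)=(1\otimes b)\,\delta a+(a\otimes1)\,\delta b .
\]
As $PC=C$, we have
\begin{equation}\label{eq-innerpart}
(\delta a)\,C=a\otimes1-1\otimes a\qquad(a\in\cO).
\end{equation}

\subsection{The flow}

We now integrate the equation $\dot x=P\sh s$, $\dot s=-(N-1)x$. Its coefficients are not polynomial, so we use rapid decay to solve it in a Sobolev algebra, of the kind considered for groups in \cite{Laf}.

\begin{proposition}\label{prop-flow}
There is a flow $(\alpha_t)$ over $M$ whose map $\delta$ is the derivation above. For $a\in\cO$, the function $t\mapsto\alpha_t(a)$ extends analytically to a neighbourhood of $0$ in operator norm. The operator $\Delta$ acts on $D_k$ as a scalar $\lambda_k$, with $\lambda_1=N-1$, and $\|\delta a\|_2^2=\langle a,\Delta a\rangle$.
\end{proposition}

\begin{proof}
Let $A=M*W^*(s)$, let $\cP$ be the $*$-algebra generated by $x$ and $s$, and let $\cP_d$ be the polynomials of degree at most $d$. Write $a^{[d]}$ for the component of $a\in L^2(A)$ in $\cP_d\ominus\cP_{d-1}$.

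\smallskip
\emph{Step 1: a Banach algebra.} The space $L^2(A)$ is the Fock space
\[
\bigoplus_{n\ge0}L^2(M)\otimes\big(\C^N\otimes L^2(M)\big)^{\otimes n},
\]
on which $s_j=\ell_j+\ell_j^*$ and $\ell_i^*m\ell_j=\delta_{ij}\tau(m)$ for $m\in M$. By the Wick formula, $a\in\cP_d$ is a sum of operators indexed by $0\le p\le n\le d$. The term $(p,n)$ is obtained from the $n$-th Fock component of $a$ by the substitution
\[
m_0\otimes e_{j_1}\otimes\dots\otimes e_{j_n}\otimes m_n\longmapsto m_0\ell_{j_1}\cdots\ell_{j_p}\,m_p\,\ell^*_{j_{p+1}}\cdots\ell_{j_n}^*m_n .
\]
Expand every $m_i$ with $i\ne p$ in an orthonormal basis. The term becomes $\sum L_\xi c_{\xi\eta}L_\eta'^{\,*}$, where $(L_\xi)$ and $(L'_\eta)$ are families of isometries with orthogonal ranges. The $c_{\xi\eta}\in\cO$ have degree at most $d$, and $\sum\|c_{\xi\eta}\|_2^2\le\|a\|_2^2$. The norm of the term is at most $(\sum\|c_{\xi\eta}\|^2)^{1/2}$. So (S3) gives, with new constants,
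\[
\|a\|\le c(1+d)^r\|a\|_2\qquad(a\in\cP_d).
\]

Let $\mathcal B\subset A$ be the completion of $\cP$ for the norm
\[
\|a\|_{\mathcal B}=\sum_d(1+d)^{r+1}\|a^{[d]}\|_2 .
\]
For $k\le l$, the products $a^{[k]}b^{[l]}$ and $b^{[l]}a^{[k]}$ have components only in degrees $l-k,\dots,l+k$. Their $\mathcal B$-norms are therefore at most
\[
c\,(2k+1)(1+2l)^{r+1}(1+k)^r\|a^{[k]}\|_2\|b^{[l]}\|_2 .
\]
So multiplication is bounded on $\mathcal B$. The involution is isometric, and the inclusion $\mathcal B\subset A$ is continuous.

\smallskip
\emph{Step 2: the vector field.} The coaction of $O_N^+$ extends to $\cP$ by $s_i\mapsto\sum_js_j\otimes u_{ji}$. It preserves the law of $s$, whose moments are sums over non-crossing pairings. By freeness, it preserves $\tau$ and commutes with $E_M$.

Let $\cI\subset\mathcal B$ be the closure of the invariant polynomials. Let $\cV\subset\mathcal B^N$ be the closure of the polynomial tuples that transform like $x$. We record three consequences of the definitions:
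\begin{itemize}
\item $E_M(\cI)=\C$, and every tuple in $\cV$ is odd.
\item If $y,z\in\cV$ and $w\in\cI$, then $(y_iw)_i$ and $(wy_i)_i$ lie in $\cV$, and $\sum_iy_iwz_i\in\cI$.
\item If $y^1,\dots,y^n\in\cV$, then the tensor $\big(\tau(y^1_{i_1}\cdots y^n_{i_n})\big)$ is fixed by $u^{\otimes n}$.
\end{itemize}

For $y\in\cV$, define an operator on $\cI$ by $\Psi_y(w)=\frac12\big(w-\sum_iy_iwy_i\big)$. The same formula for $y=x$ defines an operator on $L^2(A)$. It kills $1$, and acts as $(1-\Theta)/2$ on $L^2(A)\ominus L^2(M)$, a multiple of the coarse bimodule. It changes degrees by at most $2$. Since $E_M$ preserves each $\cP_d$, every component $w^{[d]}$ of $w\in\cI$ lies in $\C\oplus(L^2(A)\ominus L^2(M))$. It follows that
\[
\|\Psi_x^n\|_{\cI\to\cI}\le(4n+1)(1+2n)^{r+1}\Big(\frac{1+\rho}2\Big)^n .
\]
Thus some power of $\Psi_y$ has norm at most $1/2$ for all $y$ near $x$. On a ball $\mathcal U$ around $(x,s)$ in the complex Banach space $\cV\times\cV$, the series
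\[
w(y,z)=\frac14\sum_{n\ge0}\Psi_y^n\Big(\sum_j(y_jz_j+z_jy_j)\Big)
\]
converges uniformly. Define $X:\mathcal U\to\cV\times\cV$ by
\[
X(y,z)=\Big(\big(z_i-y_iw(y,z)-w(y,z)y_i\big)_i,\ -(N-1)y\Big).
\]
This map is a uniform limit of noncommutative polynomial maps, and it commutes with the involution. We have $w(x,s)=(2+2\Theta)^{-1}T^*\sh s$. Hence
\[
X(x,s)=\big(P\sh s,\,-(N-1)x\big),
\]
and in particular $P\sh s\in\cV$.

\smallskip
\emph{Step 3: the trace identity.} Extend the components $\delta_j$ of $\delta$ to $\cP$ by $\delta_j(s_i)=0$. We claim that
\begin{equation}\label{eq-conj}
\tau(\delta_jg)=(N-1)\,\tau(x_jg)\qquad(g\in\cP).
\end{equation}
Suppose first that $g\in D_k$. The left side equals $\tau(s_j\,(\delta g\sh s))$. Since $P\sh s\in\cV$, it defines an intertwiner from $H_k$ to $\C^N$. So both sides vanish for $k\ne1$. For $k=1$, the matrix $(\tau(P_{ij}))$ is scalar with trace $N-1$, while $\tau(x_jx_i)=\delta_{ij}/N$. This proves the claim on $\cO$.

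It remains to treat an alternating product $g$ of centred elements of $\cO$ and of $\C\langle s\rangle$, containing at least one of the latter. Then $\tau(x_jg)=0$. Each term of $\delta_jg$ has the form $(g'\otimes g'')\,\delta_jm$ with $m\in\cO$, where $E_Mg'=0$ or $E_Mg''=0$. Such a term has trace zero. This proves \eqref{eq-conj}.

For a holomorphic function $f$ on $\mathcal U$, write $Xf$ for its derivative along $X$. Let $f$ be a noncommutative polynomial. Denote the free difference quotients by $\partial$ and the cyclic derivatives by $\mathcal D$. Then
\[
\tau\big(Xf(x,s)\big)=\sum_{i,j}\tau\big(\mathcal D_{x_i}f\cdot(P_{ij}\sh s_j)\big)-(N-1)\sum_j\tau(x_j\,\mathcal D_{s_j}f).
\]
The identity $\tau(s_jg)=\tau(\partial_{s_j}g)$ of \cite{Voi} implies that
\[
\tau\big(g\cdot(K\sh s_j)\big)=\tau\big((\partial_{s_j}g)^{\mathrm{flip}}K\big)\qquad(K\in M^e).
\]
On monomials one checks that $(\partial_{s_j}\mathcal D_{x_i}f)^{\mathrm{flip}}=\partial_{x_i}\mathcal D_{s_j}f$. So the first sum equals $\sum_j\tau(\delta_j\mathcal D_{s_j}f)$, and \eqref{eq-conj} gives
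\begin{equation}\label{eq-liouville}
\tau\big(Xf(x,s)\big)=0 .
\end{equation}

\smallskip
\emph{Step 4: integration.} Let $\mathcal A$ be the algebra of functions $\mathcal U\to\mathcal B$ that are uniform limits of noncommutative polynomials on every smaller concentric ball. It contains the components of $X$. By the Cauchy estimates, $\mathcal A$ is stable under $f\mapsto Xf$, and \eqref{eq-liouville} holds for all $f\in\mathcal A$. Hence $\tau(X^nf(x,s))=0$ for every polynomial $f$ and every $n\ge1$.

Let $\phi_t$ be the local holomorphic flow of $X$. For small real $t$, the tuple $\phi_t(x,s)$ is self-adjoint. The function $\tau(f(\phi_t(x,s)))$ is analytic in $t$, and all its derivatives vanish at $0$. So $\phi_t(x,s)$ has the same law as $(x,s)$. This defines an embedding $\alpha_t:A\to A$, which is graded because the tuples in $\cV$ are odd.

For small $t$, the series $\phi_t=\sum_nt^nX^n(\mathrm{id})/n!$ converges uniformly on a fixed ball around $(x,s)$. So $\phi_t$ is a uniform limit of polynomial maps there. As $\alpha_{t'}$ is norm continuous, for small $t$ and $t'$ we get
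\[
\alpha_{t'}\big(\phi_t(x,s)\big)=\phi_t\big(\phi_{t'}(x,s)\big)=\phi_{t+t'}(x,s).
\]
Thus $\alpha_{-t}$ is the inverse of $\alpha_t$. For $a\in\cO$, the function $\alpha_t(a)$ is analytic in $t$, with derivative $\delta a\sh s$ at $0$.

\smallskip
\emph{Step 5: the generator.} Since $\alpha_t(x)\in\cV$, the map $\Pi_l\alpha_t|_{D_k}$ is an intertwiner. By Schur's lemma, $E_M\alpha_t$ acts on $D_k$ as a scalar $m_k(t)$. This scalar is real, since $D_k$ is $*$-invariant. For $a\in\cO$,
\[
2\sum_k\big(1-m_k(t)\big)\|\Pi_ka\|_2^2=\|\alpha_t(a)-a\|_2^2=t^2\|\delta a\|_2^2+O(t^3).
\]
Hence $m_k(t)=1-\lambda_kt^2/2+O(t^3)$ for certain numbers $\lambda_k$, and $\|\delta a\|_2^2=\sum_k\lambda_k\|\Pi_ka\|_2^2$. Finally, $\lambda_1=\sum_i\|\delta x_i\|_2^2=\Tr P=N-1$.
\end{proof}

\subsection{The Laplace operator}

In the parametrisation of \cite[Theorem 7.5]{DFW}, the next theorem says that $-\Delta$ is the invariant generator with $(b,\nu)=(N-2,\mu)$. Its Laplace part comes from the directions orthogonal to the inner derivations.

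\begin{theorem}\label{thm-laplace}
The eigenvalues of $\Delta$ are
\[
\lambda_k=(N-2)\,q_k'(1)+\int\frac{1-q_k(t)}{1-t}\,d\mu(t)=(N-2)\,q_k'(1)+G_0-G_k .
\]
The derivation $\delta_ha=(\delta a)P_h$ satisfies $\|\delta_ha\|_2^2=(N-2)\langle a,\Delta_+a\rangle$. The bimodule generated by its range, which is the tangent bimodule of $\Delta_+$ in the sense of \cite{CS}, is isomorphic to $L^2(M^e)^{\oplus(N-2)}$.
\end{theorem}

\begin{proof}
Let $\Theta_t$ be the self-adjoint operator $w\mapsto\sum_i\alpha_t(x_i)wx_i$ on $L^2(A)$. By \eqref{eq-addition}, $m_k(t)=\langle1,q_k(\Theta_t)1\rangle$. Write
\[
q_k(r)=1+q_k'(1)(r-1)+(r-1)^2f_k(r),
\]
where $f_k$ is a polynomial. Then
\[
m_k(t)=1+q_k'(1)\big(m_1(t)-1\big)+\big\langle(\Theta_t-1)1,\,f_k(\Theta_t)(\Theta_t-1)1\big\rangle .
\]
Since $1\otimes x_i=(T_i-C_i)/2$, $T^*P=0$ and $C^*P=C^*$, we have
\[
(\Theta_t-1)1=t\sum_i(P\sh s)_i\,x_i+O(t^2)=-\frac t2\,C^*\sh s+O(t^2).
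\]
As $C^*C=2-2\Theta$, the last term in the formula for $m_k(t)$ is
\[
\frac{t^2}2\int(1-r)f_k(r)\,d\mu(r)+O(t^3)=\frac{t^2}2\big(q_k'(1)-G_0+G_k\big)+O(t^3).
\]
Comparing coefficients of $t^2$, and using $\lambda_1=N-1$, gives the formula for $\lambda_k$.

By \eqref{eq-innerpart} and \eqref{eq-green},
\[
\|\delta a\|_2^2-\|\delta_ha\|_2^2=\|(\delta a)\tilde v\|_2^2=\sum_k(G_0-G_k)\|\Pi_ka\|_2^2 .
\]
This gives the formula for $\|\delta_ha\|_2^2$. The $\delta_hx_i$ are the rows of $P_h$, so they generate the bimodule $M_{1\times N}(L^2(M^e))P_h$. Since $1_N-P_h=vv^*+\tilde v\tilde v^*$ is equivalent to $1_2$ and the algebra is finite, $P_h$ is equivalent to $1_{N-2}$.
\end{proof}

\subsection{The curvature inequality}

\begin{proposition}\label{prop-contr}
The flow is contracting, with $\lambda=N-1$ and $\kappa=G_0$.
\end{proposition}

\begin{proof}
By \eqref{eq-G}, $G_0<N-1$. Take two copies of $x$ in a graded algebra. Call them $x$ and $x'$, and mark the objects attached to $x'$ with a prime. Put
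\[
H=P+P'-1,\qquad O=\sgn H,\qquad w=v^*v',
\]
where $\sgn0=1$. Then $O$ is an even real self-adjoint unitary.

We have $P'H=P'P$ and $P'H^2=H^2P'=P'PP'$. Hence
\[
\Tr(P'PO)=\Tr(P'|H|)=\Tr\big((P'PP')^{1/2}\big).
\]
Now $P'-P'PP'=(P'v)(P'v)^*$, whereas $(P'v)^*(P'v)=1-ww^*$. The function $r\mapsto1-\sqrt{1-r}$ vanishes at $0$, so it has the same trace on these two operators. Since $\Tr P=\Tr P'$, we obtain
\begin{equation}\label{eq-bures}
\|PO-P'\|_2^2=2\Tr\big(P'-(P'PP')^{1/2}\big)=2-2\|w\|_1 .
\end{equation}

We next compare this with $T-T'$. Let $Z=|T'|\,|T|^{-1}$, with polar decomposition $Z=V|Z|$, and put $g=|Z|+|Z|^{-1}\ge2$. Then
\[
(T-T')|T|^{-1}=v-v'Z,\qquad(T-T')|T'|^{-1}=vZ^{-1}-v',\qquad Z+(Z^{-1})^*=Vg .
\]
Since $\|w\|\le1$, we have $\operatorname{Re}\tau(wVg)\le2\|w\|_1+\tau(g-2)$. Therefore
\begin{align}
\big\|(T-T')|T|^{-1}\big\|_2^2+\big\|(T-T')|T'|^{-1}\big\|_2^2&=\tau(g^2)-2\operatorname{Re}\tau(wVg)\notag\\
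&\ge\tau(g^2-2g)+4-4\|w\|_1\notag\\
&\ge4-4\|w\|_1 .\label{eq-polar}
\end{align}

Put $d=x-x'$. The entries of $T-T'$ are $d_i\otimes1+1\otimes d_i$. Each $d_i$ is odd, so $\Pi_kd_i=0$ for even $k$. Thus \eqref{eq-green} with $\epsilon=1$ gives
\[
\big\|(T-T')|T|^{-1}\big\|_2^2\le G_0\|d\|_2^2 .
\]
The same bound holds with $|T'|$ in place of $|T|$. By \eqref{eq-bures} and \eqref{eq-polar}, $\|PO-P'\|_2^2\le G_0\|d\|_2^2$.
\end{proof}

\subsection{Random words}

Let $\varphi(z)=\sum_ix_izx_i$, a self-adjoint contraction on $L^2(M)$. The next proof is a variant of Dabrowski's use of derivations to establish factoriality \cite{Dab10}.

\begin{lemma}\label{lem-mix}
For every $z\in L^2(M)$, $\varphi^n(z)\to\tau(z)1$ in $2$-norm.
\end{lemma}

\begin{proof}
Let $z\in M$ be a self-adjoint unitary with $zx_i=\epsilon x_iz$ for all $i$, where $\epsilon=\pm1$. Apply $\alpha_t$ to this relation, divide by $t$, and let $t\to0$. In $2$-norm,
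\[
t^{-1}\big(\alpha_t(z)x_i-\epsilon x_i\alpha_t(z)\big)\longrightarrow-\big((z\otimes1-\epsilon\,1\otimes z)P\sh s\big)_i .
\]
Project onto the first chaos. The left side becomes $(1\otimes x_i-\epsilon\,x_i\otimes1)\zeta_t\sh s$ for some row $\zeta_t$. The column multiplying $\zeta_t$ is $-C$ or $T$, and both are annihilated by $P_h$. Hence
\[
P_h(z\otimes1-\epsilon\,1\otimes z)P=0 .
\]
Conjugation by $z\otimes1$ or by $1\otimes z$ either fixes or exchanges $vv^*$ and $\tilde v\tilde v^*$. So both unitaries commute with $P_h$, and $P_h=\epsilon(z\otimes z)P_h$. Moreover $(z\otimes z)v=\epsilon v(z\otimes z)$, and likewise for $\tilde v$. Taking traces, we find
\[
N-2=(\epsilon N-2)\,\tau(z)^2 .
\]
Since $N\ge3$, this forces $\epsilon=1$ and $z=\pm1$. In particular, $M$ is a factor.

Now let $0\ne z\in L^2(M)$ satisfy $\varphi(z)=\epsilon z$. Then $\sum_i\|zx_i-\epsilon x_iz\|_2^2=0$. If $\epsilon=1$, then $z$ is central and hence scalar. If $\epsilon=-1$, then $z^*z$ and $z^2$ are central, so $z$ is a multiple of a self-adjoint unitary. This has just been excluded. The lemma follows from the spectral theorem.
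\end{proof}

\begin{proposition}\label{prop-flat}
The flow has flat high frequencies.
\end{proposition}

\begin{proof}
For a word $I=(i_1,\dots,i_m)$ write $x_I=x_{i_1}\cdots x_{i_m}$. Note that $\sum_{|I|=m}x_Ix_I^*=\sum_{|I|=m}x_I^*x_I=1$. For odd $m$, put
\[
y_m=\sum_{|I|=m}\big(g_I\operatorname{Re}x_I+g_I'\operatorname{Im}x_I\big),
\]
where the $g_I,g_I'$ are independent standard real Gaussian variables. This element is odd and self-adjoint. The set of words is closed under reversal, so
\begin{equation}\label{eq-cov}
\E(y_m\otimes y_m)=\sum_{|I|=m}x_I\otimes x_I^*=\Theta^m .
\end{equation}

\smallskip
\emph{Proof of} (H1). Let $(\xi_m)$ be the Markov chain on $\{0,1,2,\dots\}$ that starts at $0$ and moves from $k$ to $k+1$ or $k-1$ with probabilities $a_k/U_k$ and $a_{k-1}/U_k$. By \eqref{eq-rec}, $t^m=\E\,q_{\xi_m}(t)$. So \eqref{eq-cov} and \eqref{eq-addition} give
\[
\E\|\Pi_ky_m\|_2^2=\mathbb P(\xi_m=k).
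\]
In particular $\E\|y_m\|_2^2=1$. Differentiating \eqref{eq-rec} at $1$ shows that $q'_{\xi_m}(1)-m$ is a martingale, and its increments are bounded by \eqref{eq-incr}. Put $\Lambda_m=\E\lambda_{\xi_m}$. By Theorem \ref{thm-laplace},
\[
\Lambda_m=(N-2)m+O(1),\qquad\E\|\Delta y_m-\Lambda_my_m\|_2^2=\operatorname{Var}(\lambda_{\xi_m})=O(m).
\]

\smallskip
\emph{Proof of} (H2). By \eqref{eq-cov},
\[
R_m:=\E\,\delta y_m(\delta y_m)^*=\sum_I\delta x_I(\delta x_I)^* .
\]
The Leibniz rule writes $\delta x_I$ as a sum over the positions $p=1,\dots,m$. If $I=(I',i,I'')$ with $i$ in position $p$, the corresponding term is $(x_{I'}\otimes x_{I''})\delta x_i$. We use $\delta x_i(\delta x_j)^*=P_{ij}$, and sum first over the letters outside the two chosen positions. This gives
\begin{equation}\label{eq-R}
R_m=\sum_p(\varphi^{p-1}\otimes\varphi^{m-p})(Y_0)+\sum_{p<p'}(\varphi^{p-1}\otimes\varphi^{m-p'})\big(Y_{p'-p}+Y^*_{p'-p}\big),
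\end{equation}
where $Y_0=\sum_iP_{ii}$ and, for $n\ge0$,
\[
Y_{n+1}=\sum_{i,j}(1\otimes x_j)\,\Xi_n(P_{ij})\,(x_i\otimes1),\qquad\Xi_n(Y)=\sum_{|I|=n}(1\otimes x_I)\,Y\,(x_I^*\otimes1).
\]

We show that $\sum_n\|Y_n\|_2<\infty$. The map $\Xi_n$ is a contraction on $L^2(M^e)$, by the Cauchy--Schwarz inequality for operators. On an elementary tensor,
\[
\|\Xi_n(a\otimes b)\|_2=\Big\|\sum_{|I|=n}ax_I^*\otimes bx_I\Big\|_2\le\|a\|\,\|b\|\,\|\Theta^n\|_2\le\|a\|\,\|b\|\,\rho^n .
\]
We have $P_{ij}=\delta_{ij}-\frac12\sum_{l\ge0}(-1)^lT_i\Theta^lT_j$. The element $T_i\Theta^lT_j$ has norm at most $4\rho^l$, and it is a sum of $4N^l$ elementary tensors of norm at most one. Hence, for $0<\vartheta<1$,
\[
\|\Xi_n(T_i\Theta^lT_j)\|_2\le4\min(\rho^l,N^l\rho^n)\le4\,(\rho^{1-\vartheta}N^\vartheta)^l\rho^{\vartheta n}.
\]
For small $\vartheta$ this is summable over $l$ and $n$, as required.

By Lemma \ref{lem-mix}, $(\varphi^p\otimes\varphi^{p'})(Y)\to\tau(Y)1$ as $p,p'\to\infty$, for each $Y\in L^2(M^e)$. Dominated convergence in \eqref{eq-R} shows that $R_m/m$ converges in $2$-norm to a scalar. Since $\tau(R_m)=\E\langle y_m,\Delta y_m\rangle=\Lambda_m$, we conclude that $R_m/\Lambda_m\to1$.

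\smallskip
\emph{Proof of} (H3). Put
\[
R_m'=\E\,(\delta y_m)^*\delta y_m=\sum_I(\delta x_I)^*\delta x_I\in M_N(M^e),
\]
and expand it over pairs of positions as before. A diagonal pair contributes $P$. A pair $p<p'$ contributes
\[
\sum_{i,j}(\delta x_i)^*(x_i\otimes1)\,\Theta^{p'-p-1}\,(1\otimes x_j)\,\delta x_j ,
\]
which has norm at most $\rho^{p'-p-1}$. A pair $p>p'$ contributes the adjoint of such a term. So $\|R_m'\|=O(m)$.

Write $\delta y_m=\sum_\nu g_\nu b_\nu$, with independent standard Gaussian variables $g_\nu$ and fixed rows $b_\nu$. The Gaussian fourth moment formula gives
\[
\E\|\delta y_m(\delta y_m)^*\|_2^2=\|R_m\|_2^2+\|R_m'\|_2^2+\sum_{\nu,\nu'}\tau\big((b_\nu b_{\nu'}^*)^2\big).
\]
The last sum is at most $\sum_{\nu,\nu'}\|b_\nu b_{\nu'}^*\|_2^2=\|R_m'\|_2^2$ in absolute value. So the whole expression is $O(m^2)$, which proves (H3).
\end{proof}

\subsection{The isomorphism}

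Let $L^\infty(P^{N-1}_+)=W^*(x_ix_j:1\le i,j\le N)$ be the von Neumann algebra of the free projective space.

\begin{theorem}\label{thm-main}
For every $N\ge3$ there is a trace-preserving isomorphism
\[
L^\infty(S^{N-1}_+)\longrightarrow W^*(s_1,s_2,\dots)
\]
that takes the antipodal map to the automorphism $s_j\mapsto-s_j$. Consequently
\[
L^\infty(S^{N-1}_+)\;\cong\;L^\infty(P^{N-1}_+)\;\cong\;L(\F_\infty).
\]
\end{theorem}

\begin{proof}
The hypotheses of Theorem \ref{thm-criterion} hold by (S4) and Propositions \ref{prop-flow}, \ref{prop-contr} and \ref{prop-flat}. This proves the first assertion.

The algebra $L^\infty(P^{N-1}_+)$ is the even part of $L^\infty(S^{N-1}_+)$, and hence is isomorphic to the even part of $\cL$. Any two free measure-preserving involutions of a non-atomic standard probability space are conjugate. So each $W^*(s_j)$ is generated by an odd Haar unitary. This identifies $\cL$ with $L(\F_\infty)$, graded by the parity of word length. The even part is the von Neumann algebra of a subgroup of index two in $\F_\infty$, and that subgroup is again free of infinite rank.
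\end{proof}

\begin{thebibliography}{99}

\bibitem{Ban} T.~Banica, Th\'eorie des repr\'esentations du groupe quantique compact libre $O(n)$, \emph{C. R. Acad. Sci. Paris} \textbf{322} (1996), 241--244.

\bibitem{BCZ} T.~Banica, B.~Collins and P.~Zinn-Justin, Spectral analysis of the free orthogonal matrix, \emph{Int. Math. Res. Not.} (2009), 3286--3309.

\bibitem{BG} T.~Banica and D.~Goswami, Quantum isometries and noncommutative spheres, \emph{Comm. Math. Phys.} \textbf{298} (2010), 343--356.

\bibitem{BCV} M.~Brannan, B.~Collins and R.~Vergnioux, The Connes embedding property for quantum group von Neumann algebras, \emph{Trans. Amer. Math. Soc.} \textbf{369} (2017), 3799--3819.

\bibitem{BV} M.~Brannan and R.~Vergnioux, Orthogonal free quantum group factors are strongly 1-bounded, \emph{Adv. Math.} \textbf{329} (2018), 133--156.

\bibitem{Chi} A.~Chirvasitu, Topological generation results for free unitary and orthogonal groups, \emph{Internat. J. Math.} \textbf{31} (2020); arXiv:1904.03974.

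\bibitem{CS} F.~Cipriani and J.-L.~Sauvageot, Derivations as square roots of Dirichlet forms, \emph{J. Funct. Anal.} \textbf{201} (2003), 78--120.

\bibitem{Dab10} Y.~Dabrowski, A note about proving non-$\Gamma$ under a finite non-microstates free Fisher information assumption, \emph{J. Funct. Anal.} \textbf{258} (2010), 3662--3674.

\bibitem{Dab14} Y.~Dabrowski, A non-commutative path space approach to stationary free stochastic differential equations, arXiv:1006.4351.

\bibitem{DFW} B.~Das, U.~Franz and X.~Wang, Invariant Markov semigroups on quantum homogeneous spaces, arXiv:1901.00791.

\bibitem{ES} M.~\'Emery and W.~Schachermayer, On Vershik's standardness criterion and Tsirelson's notion of cosiness, in \emph{S\'eminaire de Probabilit\'es XXXV}, Lecture Notes in Math. 1755, Springer, 2001.

\bibitem{GS} A.~Guionnet and D.~Shlyakhtenko, Free monotone transport, \emph{Invent. Math.} \textbf{197} (2014), 613--661.

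\bibitem{Ken} W.~S.~Kendall, Nonnegative Ricci curvature and the Brownian coupling property, \emph{Stochastics} \textbf{19} (1986), 111--129.

\bibitem{Laf} V.~Lafforgue, A proof of property (RD) for cocompact lattices of $SL(3,\mathbb R)$ and $SL(3,\mathbb C)$, \emph{J. Lie Theory} \textbf{10} (2000), 255--267.

\bibitem{OAI} OpenAI, An isomorphism of the free group factors, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Sh99} D.~Shlyakhtenko, $A$-valued semicircular systems, \emph{J. Funct. Anal.} \textbf{166} (1999), 1--47.

\bibitem{Sh09} D.~Shlyakhtenko, Lower estimates on microstates free entropy dimension, \emph{Anal. PDE} \textbf{2} (2009), 119--146.

\bibitem{Sh26a} D.~Shlyakhtenko, On the II$_1$ factors of Fuchsian groups, arXiv:2609.11074.

\bibitem{Sh26b} D.~Shlyakhtenko, On the isomorphism of semicircular algebras: free complementation in free group factors, arXiv:2610.19590.

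\bibitem{Ver} R.~Vergnioux, The property of rapid decay for discrete quantum groups, \emph{J. Operator Theory} \textbf{57} (2007), 303--324.

\bibitem{Voi} D.~Voiculescu, The analogues of entropy and of Fisher's information measure in free probability theory V, \emph{Invent. Math.} \textbf{132} (1998), 189--227.

\end{thebibliography}

\end{document}
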